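\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Fit}{\operatorname{Fit}}
\newcommand{\fpr}{\operatorname{fpr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\IF}{\mathbb{F}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\g}{\mathbf{g}}
\newcommand{\e}{\mathrm{e}}

\begin{document}

\title{Random word values in the representations of a finite group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $w$ be a nontrivial word and let $\chi$ be a faithful irreducible character of a finite group $G$. We prove that the mean of $|\chi|/\chi(1)$ over the values of $w$ decays exponentially with the generalized Fitting height of $G$, at a rate depending only on the length of $w$. Thus random elements of finite groups of growing height are asymptotically free in every faithful irreducible representation. We prove the corresponding bound for fixed points in every faithful transitive action, and a bound for Laurent polynomial identities of irreducible linear groups over any field. The special case of the regular action gives Larsen's conjecture on probabilistic identities and nonsolvable length.
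\end{abstract}

\section{Introduction}\label{sec1}

A finite group that satisfies a short law cannot be built from many layers. This principle goes back to the work of Hall and Higman on the Burnside problem. Two usual ways of counting layers are the nonsolvable length $\lambda(G)$ of Khukhro and Shumyatsky \cite{KS15} and the generalized Fitting height $h(G)$, which satisfies $h(G)\geq\lambda(G)$. Fumagalli, Leinen and Puglisi \cite{FLP} showed that $\lambda(G)$ is smaller than the length of any law of $G$. For solvable $G$, it is shown in \cite{Fit} that $h(G)$ is at most five times that length.

Larsen conjectured that the principle survives when the law holds only some of the time: if a fiber of the word map of $w$ has density at least $\rho$, then $\lambda(G)$ should be bounded in terms of $w$ and $\rho$. Bors and Shalev \cite{BS} recorded this conjecture and proved it for a class of words containing all words of length at most $8$. The orders of the nonabelian composition factors had been bounded by Larsen and Shalev \cite{LS18}.

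The proportion of solutions of $w=1$ is the mean normalized trace of $w$ in the regular representation. One can ask about this mean in any representation. If it tends to zero for all nontrivial words along a sequence of representations, then random elements are \emph{asymptotically free}. This is known for particular families, such as unitary groups \cite{Voi}, symmetric groups \cite{Nic} and iterated wreath products \cite{AV}. In this paper we show that large height alone forces it, whatever the group and whatever the faithful irreducible representation.

Throughout, $F_d$ is the free group on $X_1,\ldots,X_d$, and $\g$ is a uniformly random element of $G^d$. Our first main result is the following.

\begin{theorem}\label{charTheo}
For every $\ell\geq1$ there are $C,c>0$ with the following property. If $w\in F_d$ is a nontrivial word of length at most $\ell$ and $\chi$ is an irreducible complex character of a finite group $G$, then
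\[
\IE\,\frac{|\chi(w(\g))|}{\chi(1)}\leq C\e^{-c\,h(G/\ker\chi)}.
\]
\end{theorem}

We deduce it from the next theorem, which concerns permutation groups.

\begin{theorem}\label{permTheo}
For every $\ell\geq1$ there are $C,c>0$ with the following property. If $w\in F_d$ is a nontrivial word of length at most $\ell$ and $H$ is a subgroup of a finite group $G$, then
\[
\IP(w(\g)\in H)\leq C\e^{-c\,h(G/\operatorname{Core}_G(H))}.
\]
\end{theorem}

The exponential rate cannot be improved (Example \ref{ex1}). These theorems do not reduce to statements about fibers, since a word can have many fixed points on average while almost never being trivial (Example \ref{ex2}).

The method also works in positive characteristic, and for arbitrary linear combinations of words.

\begin{theorem}\label{rankTheo}
For all $\ell,s\geq1$ there are $C,c>0$ with the following property. Let $\IF$ be any field, let $f\in\IF[F_d]$ be a linear combination, with nonzero coefficients, of $s$ distinct words of length at most $\ell$, and let $G\leq\GL(V)$ be a finite irreducible linear group over $\IF$. Then
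\[
\IP\Bigl(\rk f(\g)\leq\frac{\dim V}{4s^28^s}\Bigr)\leq C\e^{-c\,h(G)}.
\]
\end{theorem}

In particular, the finite irreducible linear groups satisfying a given Laurent polynomial identity have bounded generalized Fitting height, independently of the dimension.

We list some consequences. The first two come from Theorem \ref{charTheo}.

\begin{corollary}\label{freeCor}
Let $G_n\leq\operatorname{U}(d_n)$ be finite irreducible groups with $h(G_n)\to\infty$. Then $d$ independent uniformly random elements of $G_n$ converge in $*$-distribution, in probability, to $d$ free Haar unitaries.
\end{corollary}

Let $G^{[k]}$ be the smallest normal subgroup of $G$ whose quotient has height at most $k$. One step of the random walk driven by $w$ already mixes along its cosets.

\begin{corollary}\label{mixCor}
Let $w$, $C$, $c$ be as in Theorem \ref{charTheo}. If $\psi:G\to\mathbb{C}$ has sum zero on every coset of $G^{[k]}$, then the function $x\mapsto\IE\,\psi(xw(\g))$ has $L^2$-norm at most $C\e^{-ck}\|\psi\|_2$.
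\end{corollary}

The other two come from Theorem \ref{permTheo}.

\begin{corollary}\label{profCor}
Let $G$ be a profinite group and $H$ a closed subgroup. Suppose that the permutation groups induced by $G$ on the cosets of the open subgroups containing $H$ have unbounded height. Then almost every $d$-tuple in $G$ freely generates a free group that acts essentially freely on the coset space of $H$.
\end{corollary}

\begin{corollary}\label{larsenCor}
If the word map of a nontrivial word $w$ on a finite group $G$ has a fiber of density at least $\rho$, then $\lambda(G)\leq h(G)\leq C_w\log(2/\rho)$. In particular, Larsen's conjecture holds.
\end{corollary}

Our results say nothing about nilpotent groups. They therefore do not settle the problem of Larsen and Shalev \cite{LS16}, whether a finitely generated residually finite group with a probabilistic identity must satisfy a law. See \cite{KOTVW,HTV,PV} for recent work on that problem.

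The proof is an induction on the length of $w$ that passes back and forth between permutation groups and linear groups. If $w(\g)$ often fixes a point, then the Fox derivative of $w$ often has small rank on a suitable module. We then show that this forces a shorter word to fix many points of a new permutation representation of large height. The linear step cannot be avoided, because almost all of the height may lie in a point stabilizer, as it does in an affine group.

Several ingredients have precedents. Following a point along the letters of a word is the method of Ab\'ert \cite{Ab}, and is also used in \cite{FLP}. Separating variables on the factors of a nonabelian chief factor is the method of \cite{Bor,BS}. Lemma \ref{structLem} is a version of the classical description of quasiprimitive linear groups (see \cite{MW}). The elimination in Proposition \ref{depProp} is a rank version of Artin's proof of the independence of characters, in the noncommutative form used by Kharchenko \cite{Kha}.

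Section \ref{sec2} fixes notation and collects the results we quote. Section \ref{sec3} contains the linear step. Theorem \ref{permTheo} is proved in Section \ref{sec4}, and the remaining results in Section \ref{sec5}. Section \ref{sec6} gives examples.

\section{Some notation and prerequisites}\label{sec2}

From now on groups are finite and act on the right. We write $\fpr(t,\Delta)$ for the proportion of points of $\Delta$ fixed by $t$, and $\rk(\phi|U)$ for the rank of a linear map $\phi$ restricted to a subspace $U$.

The generalized Fitting subgroup $\Fit^*(G)$ is the central product of the Fitting subgroup $\Fit(G)$ and the product $E(G)$ of the \emph{components} of $G$, its quasisimple subnormal subgroups. It contains its centralizer. A group is \emph{quasinilpotent} if it equals its generalized Fitting subgroup. Equivalently, every element induces an inner automorphism on every chief factor. This class is closed under normal subgroups, quotients, subdirect products and central extensions; see \cite[X.13]{HB}.

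The \emph{height} $h(G)$ is the least length of a normal series of $G$ with quasinilpotent factors. The following facts are immediate.
\begin{itemize}
\item $h(G)\leq h(N)+h(G/N)$ for $N\trianglelefteq G$.
\item The height of a subdirect product is the largest height of a factor.
\item $(G^{[i]})^{[j]}=G^{[i+j]}$ and $(G/N)^{[k]}=G^{[k]}N/N$. Also $h(G^{[k]})=h(G)-k$ for $k\leq h(G)$.
\end{itemize}
If $K$ acts on a set or module $X$, then $h(K,X)$ denotes the height of the group induced by $K$ on $X$.

We use three consequences of the classification of finite simple groups. A nonabelian finite simple group is generated by two elements \cite{AG}. Each of its elements is a commutator \cite{LOST}. Its outer automorphism group has derived length at most $3$ (see \cite{GLS}). The last fact has the following consequence.
\begin{equation}\label{schreier}
\text{If $K$ normalizes each of a set of its components, with product $E$, then } K^{[3]}\leq E\,C_K(E).
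\end{equation}

\begin{lemma}\label{dimLem}
There is an absolute constant $\kappa\geq1$ such that $h(K,X)\leq\kappa\dim X$ for every $K$-module $X$ over a field, and $h(K,X)\leq\kappa|X|$ for every $K$-set $X$.
\end{lemma}

\begin{proof}
Using permutation matrices, we may assume $K\leq\GL_n(\IF)$. Let $m$ be the largest Fitting height of a solvable subgroup of $K$. Solvable linear groups of degree $n$ have derived length $O(\log 2n)$ by \cite{New}, so $m=O(\log2n)$. By \cite[Corollary 1.2]{KS15}, $\lambda(K)\leq m$. A solvable section $N_1/N_2$ is an image of a solvable subgroup, namely a minimal supplement to $N_2$ in $N_1$, so it has height at most $m$. Hence $h(K)\leq(m+1)^2=O(n)$.
\end{proof}

For a word $v$ and a transitive $G$-set $\Delta$, put
\[
\varphi_v(\Delta):=\IE\fpr(v(\g),\Delta).
\]
This number is unchanged when $v$ is conjugated or inverted. Since the distribution of $v(\g)$ is invariant under conjugation, it equals $\IP(\delta v(\g)=\delta)$ for each $\delta\in\Delta$.

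Let $\varepsilon_m(k)$ be the supremum of $\varphi_v(\Delta)$ over all nontrivial words $v$ of length at most $m$, all groups $G$, and all transitive $G$-sets with $h(G,\Delta)>k$. Put $\varepsilon_0(k):=0$. Theorem \ref{permTheo} says that $\varepsilon_\ell(k)$ decays exponentially in $k$.

We will use $\varepsilon_m(k)$ as follows. Suppose that a subgroup of $G^{[k]}$ acts nontrivially on the transitive $G$-set $\Delta$, and that $v$ is conjugate to a nontrivial word of length at most $m$. Then
\begin{equation}\label{epsEq}
\IP(\delta v(\g)=\delta)\leq\varepsilon_m(k)\qquad\text{for all }\delta\in\Delta.
\end{equation}

\section{Linear groups}\label{sec3}

In this section $\IF$ is algebraically closed, $V$ is an irreducible $\IF G$-module and $K\trianglelefteq G$. In the proofs we replace $G$ and $K$ by their images in $\GL(V)$.

\subsection{Clifford theory}

Let $N\leq K$ be normal in $G$. Write $V=\bigoplus_{\omega\in\Omega(N)}V_\omega$ for the decomposition of $V$ into homogeneous $N$-modules. The group $G$ is transitive on $\Omega(N)$. Call $V$ \emph{$K$-primitive} if $K$ acts trivially on $\Omega(N)$ for every such $N$.

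In the $K$-primitive case we always take $N=\Fit^*(K)$ and $\Omega=\Omega(N)$. For $\omega\in\Omega$, let $N_\omega$, $F_\omega$ and $P_{\omega,p}$ be the images in $\GL(V_\omega)$ of $N$, $\Fit(K)$ and $O_p(K)$. Let $\Sigma_\omega$ be the set of nontrivial images of components of $K$. The stabilizer $G_\omega$ contains $K$ and acts on all these objects by conjugation.

Since $V_\omega$ is homogeneous, $Z(F_\omega)$ consists of scalars, and no member of $\Sigma_\omega$ fixes a nonzero vector of $V_\omega$. Put $A_{\omega,p}:=P_{\omega,p}/Z(P_{\omega,p})$.

\begin{lemma}\label{structLem}
Let $V$ be $K$-primitive and let $\omega\in\Omega$.
\begin{enumerate}
\item $F_\omega$ has class at most $2$. Each $A_{\omega,p}$ is an $\IF_p$-space on which commutation induces a nondegenerate alternating form.
\item Suppose that $K^{[j]}$ acts trivially on $\Sigma_\omega$ and, for every prime $p$, on every composition factor of the $G_\omega$-module $A_{\omega,p}\otimes\overline{\IF}_p$. Then $h(K,V)\leq j+4$.
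\end{enumerate}
\end{lemma}

\begin{proof}
For (1): An abelian normal subgroup of $G$ contained in $K$ is central in $K$, because $K$ preserves its eigenspaces. Let $P=O_p(K)$. If $P$ had class $c\geq3$, then $\gamma_{c-1}(P)$ would be abelian and noncentral. So $P$ has class at most $2$. If $P/Z(P)$ had exponent $p^{a+1}$ with $a\geq1$, then $P^{p^a}$ would be abelian and noncentral. So $P/Z(P)$ is elementary abelian. The form is nondegenerate by the definition of $A_{\omega,p}$, and it takes values in a group of order at most $p$ because $Z(P_{\omega,p})$ is cyclic.

For (2): The hypothesis holds for all $\omega$, by conjugation. Put $D=K^{[j]}$. A $p'$-element of $D$ acts trivially on $A_{\omega,p}$ and on $Z(P_{\omega,p})$, hence on $P_{\omega,p}$. Therefore $O^p(D)$ centralizes $O_p(K)$ for every $p$, and $D^{[1]}$ centralizes $\Fit(K)$.

Each component of $K$ is nontrivial on some $V_\omega$, and distinct components commute. So $D$ normalizes every component of $K$. By the fact behind \eqref{schreier}, $D^{[3]}$ induces inner automorphisms on $E(K)$. Thus $D^{[3]}\leq E(K)C_K(\Fit^*(K))\leq\Fit^*(K)$, and $D^{[4]}=1$.
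\end{proof}

\begin{lemma}\label{rankLem}
Let $V$ be $K$-primitive, and let $U$ be a subspace of $V_\omega$.
\begin{enumerate}
\item If $b,y\in F_\omega$ preserve $U$ and do not commute, then $\rk(b-1|U)\geq\frac12\dim U$.
\item Let $S\in\Sigma_\omega$ and $t\in G_\omega$ with $S^t\neq S$. If $S$ and $S^t$ preserve $U$, then $\rk(e-e^t|U)\geq\frac14\dim U$ for some $e\in S$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1): We have $b^y=\zeta b$ for a scalar $\zeta\neq1$. So $y$ maps the fixed space of $b$ on $U$ to a different eigenspace of $b$.

For (2): The quasisimple group $S$ is generated by two commutators and fixes no nonzero vector. So some commutator $eye^{-1}y^{-1}$, with $e,y\in S$, has fixed space of dimension at most $\frac12\dim U$ on $U$. Let $Y$ be the kernel of $e-e^t$ on $U$. If $x\in Y$ and $xy\in Y$, then
\[
xey=xe^ty=xye^t=xye,
\]
so $x$ is fixed by this commutator. Hence $\dim(Y\cap Yy^{-1})\leq\frac12\dim U$, and $Y$ has codimension at least $\frac14\dim U$.
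\end{proof}

\subsection{A permutation representation attached to a module}

We first show that elements close to the identity in rank have many fixed points in a suitable action.

\begin{lemma}\label{smallLem}
If $h(K,V)\geq5$, then there is a transitive $G$-set $\Delta$, on which $K$ acts nontrivially, such that $\fpr(t,\Delta)\geq\frac12$ whenever $\rk(t-1|V)\leq\frac1{16}\dim V$.
\end{lemma}

\begin{proof}
A cycle of $t$ of length $l$ on $\Omega(N)$ contributes at least $(l-1)\dim V_\omega$ to the rank of $t-1$. So if $K$ acts nontrivially on some $\Omega(N)$, we can take $\Delta=\Omega(N)$.

Now let $V$ be $K$-primitive. By Lemma \ref{structLem}(2) with $j=0$, the group $K$ moves some point $z$ of $F_\omega\sqcup\Sigma_\omega$. Let $\Delta$ be the $G$-orbit of the pair $(\omega,z)$.

If $\rk(t-1|V)\leq\frac1{16}\dim V$, then at least half of all $\omega\in\Omega$ are fixed by $t$ and satisfy $\rk(t-1|V_\omega)<\frac18\dim V_\omega$. For such an $\omega$ we have $\rk(e-e^t|V_\omega)<\frac14\dim V_\omega$ for all $e\in N_\omega$. By Lemma \ref{rankLem}(2), $t$ fixes $\Sigma_\omega$ pointwise.

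Every nontrivial $b\in F_\omega$ has $\rk(b-1)\geq\frac12\dim V_\omega$, since either $b$ is scalar or Lemma \ref{rankLem}(1) applies. Taking $b=e^{-1}e^t$ shows that $t$ centralizes $F_\omega$. So $t$ fixes every point of $\Delta$ above $\omega$.
\end{proof}

Suppose that $\Delta\to\Omega(N)$ is a map of transitive $G$-sets. We call $t\in G$ \emph{$\omega$-small} if $t\in G_\omega$ and $t$ fixes at least half of the fiber $\Delta_\omega$ above $\omega$.

\begin{proposition}\label{deltaProp}
Suppose that $h:=h(K,V)\geq9$, and put $r:=(h-4)/(16\kappa)$. Then there are a normal subgroup $N\leq K$ of $G$, a transitive $G$-set $\Delta$ on which $K$ acts nontrivially, and a $G$-map $\Delta\to\Omega(N)$, such that one of the following holds.
\begin{enumerate}
\item[(A)] $\Delta=\Omega(N)$.
\item[(B)] $V$ is $K$-primitive, $N=\Fit^*(K)$, and every $t\in G_\omega$ that is not $\omega$-small moves more than $r$ members of $\Sigma_\omega$.
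\item[(C)] $V$ is $K$-primitive, $N=\Fit^*(K)$, and there is a prime $p$ such that every $t\in G_\omega$ that is not $\omega$-small satisfies $\rk(t-1|A_{\omega,p})>r$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $V$ is not $K$-primitive, we have (A). Otherwise fix $\omega$ and apply Lemma \ref{structLem}(2) with $j=h-5$. There are two possibilities.

The first is that some $G_\omega$-orbit $\Sigma\subseteq\Sigma_\omega$ has $h(K,\Sigma)\geq h-4$. Then $|\Sigma|\geq(h-4)/\kappa$ by Lemma \ref{dimLem}, and we put $\Delta_\omega=\Sigma$.

The second is that some composition factor $X$ of some $A_{\omega,p}\otimes\overline{\IF}_p$ has $h(K,X)\geq h-4\geq5$. Then $\dim X\geq(h-4)/\kappa$, and we let $\Delta_\omega$ be the $G_\omega$-set that Lemma \ref{smallLem} provides for $X$.

The $G$-set induced from $\Delta_\omega$ satisfies (B) in the first case and (C) in the second.
\end{proof}

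\subsection{Linear dependence of group elements}

For $s\geq1$, put
\[
\eta_s:=\frac{1}{2s^28^s},\qquad a_s:=\lceil48\kappa s^2\rceil+5.
\]

\begin{proposition}\label{depProp}
Suppose that $h(K,V)\geq a_s$, let $\Delta$ be as in Proposition \ref{deltaProp}, and let $W\neq0$ be a $K$-submodule of $V$. There is a probability measure $\mu$ on $\Delta$ with the following property. If $f=\sum_{j=1}^sc_jt_j$, with $c_j\in\IF^{\ast}$ and $t_j\in G$, satisfies $\rk(f|W)\leq\eta_s\dim W$, then
\[
\mu\{\delta\in\Delta\mid\delta t_j=\delta t_1\text{ for some }j\neq1\}\geq\tfrac14.
\]
\end{proposition}

\begin{proof}
We have $W=\bigoplus_\omega W_\omega$ with $W_\omega=W\cap V_\omega$. Let $\mu$ give the fiber $\Delta_\omega$ total mass $\dim W_\omega/\dim W$, spread uniformly. Put $v_j=t_jt_1^{-1}$. Call $\omega$ \emph{regular} if no $v_j$ with $j\neq1$ is $\omega$-small. We claim that
\begin{equation}\label{localEq}
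\rk(f|W_\omega)\geq8^{-s}\dim W_\omega\qquad\text{for regular }\omega.
\end{equation}

Assume this for the moment. Join distinct $\omega,\omega'$ if $\omega t_i=\omega't_j$ for some $i,j$. This graph has degrees below $s^2$, so it can be colored with $s^2$ colors. Within a color class, the spaces $W_\omega f$ are independent. Therefore
\[
\rk(f|W)\geq s^{-2}8^{-s}\sum_{\omega\text{ regular}}\dim W_\omega .
\]
So the nonregular $\omega$ carry at least half of $\dim W$. Above each of them, some $v_j$ with $j\neq1$ fixes at least half of the fiber. This gives the proposition.

To prove \eqref{localEq}, let $I=\{i\mid v_i\in G_\omega\}$. Composing $f$ with $t_1^{-1}$ and with the projection onto $V_\omega$ gives a map
\[
\Phi=\sum_{i\in I}b_iv_i:W_\omega\to V_\omega,\qquad b_i=c_i,
\]
of rank at most $\rk(f|W_\omega)$. In case (A) we have $I=\{1\}$ and are done.

In the other cases we remove the indices $j\in I\setminus\{1\}$ one at a time. At each stage the coefficients $b_i$ will lie in the unital algebra generated by a set $T\subseteq N_\omega$ with $|T|\leq s^2$. Initially $T$ is empty. If $e\in N_\omega$ commutes with $T$, then
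\[
e\Phi-\Phi e^{v_j}=\sum_{i\in I}b_i\bigl(e-e^{v_jv_i^{-1}}\bigr)v_i .
\]
This map has rank at most $2\rk\Phi$, because $W_\omega$ is $N$-invariant. Its $j$-th coefficient is zero, and coefficients that were zero stay zero. We replace $\Phi$ by this map and add the elements $e^{v_jv_i^{-1}}$, $i\in I$, to $T$. The new first coefficient is $b_1(e-e^{v_j})$.

We show that $e$ can be chosen with
\begin{equation}\label{quarterEq}
\rk(e-e^{v_j}|U)\geq\tfrac14\dim U,\qquad\text{where }U:=W_\omega b_1.
\end{equation}
Note that $U$ is invariant under the centralizer of $T$ in $N_\omega$. Also $v_j$ is not $\omega$-small, and $r>3s^2$.

In case (B), each element of $T$ will lie in a member of $\Sigma_\omega$. Since $v_j$ moves more than $2s^2$ members, there is $S\in\Sigma_\omega$ such that $S^{v_j}\neq S$ and both $S$ and $S^{v_j}$ centralize $T$. Choose $e\in S$ by Lemma \ref{rankLem}(2).

In case (C), we will have $T\subseteq P_{\omega,p}$. Let $Z$ be the span of the image of $T$ in $A_{\omega,p}$. The vectors $\bar e$ with $\bar e,\bar e^{v_j}\in Z^\perp$ form a subspace of codimension at most $2s^2$. Since $v_j-1$ has rank greater than $3s^2$, one of them satisfies $\bar e^{v_j}-\bar e\notin Z$. Lift it to $e$, and put $b=e^{-1}e^{v_j}$. Then $e$ and $b$ centralize $T$, and $b$ fails to commute with some $y\in P_{\omega,p}$ that centralizes $T$. As $e-e^{v_j}=e(1-b)$, Lemma \ref{rankLem}(1) gives \eqref{quarterEq}.

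After fewer than $s$ steps, $\Phi=b_1$. Its rank on $W_\omega$ is at least $4^{-s}\dim W_\omega$ and at most $2^s\rk(f|W_\omega)$. This proves \eqref{localEq}.
\end{proof}

\begin{corollary}\label{depCor}
Let $f=\sum_{j=1}^sc_ju_j\in\IF[F_d]$ with all $c_j\neq0$. Suppose that each $u_ju_1^{-1}$ with $j\neq1$ is conjugate to a nontrivial word of length at most $m$. If $K\leq G^{[k]}$ and $h(K,V)\geq a_s$, then every $K$-submodule $W\neq0$ of $V$ satisfies
\[
\IP\bigl(\rk(f(\g)|W)\leq\eta_s\dim W\bigr)\leq4s\,\varepsilon_m(k).
\]
\end{corollary}

\begin{proof}
Put $t_j=u_j(\g)$. Neither $\Delta$ nor $\mu$ depends on $\g$. By \eqref{epsEq}, the set in Proposition \ref{depProp} has expected measure at most $s\varepsilon_m(k)$. Now apply Markov's inequality.
\end{proof}

\section{Permutation groups}\label{sec4}

In this section $w$ is a cyclically reduced word of length $\ell\geq1$. The group $G$ acts faithfully and transitively on a set $\Lambda$, and $H$ is the stabilizer of a point $\alpha$. For $N\trianglelefteq G$, put
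\[
q(N):=\IP(w(\g)\in HN).
\]
This is the probability that $w(\g)$ stabilizes the orbit $\alpha N$. It is monotone in $N$, and $q(1)=\varphi_w(\Lambda)$. We fix $k\geq0$ and write $\varepsilon:=\varepsilon_{\ell-1}(k)$.

\subsection{Changing one variable}

Fix a variable $X$ of $w$, and let $X^{e_1},\ldots,X^{e_s}$ be its occurrences, from left to right. Thus $s\leq\ell$ and $e_j=\pm1$. Let $u_j$ be the suffix of $w$ that starts just after the $j$-th occurrence if $e_j=1$, and at that occurrence if $e_j=-1$.

The words $u_j$ are distinct because $w$ is reduced. For $j\neq1$, the word $u_1u_j^{-1}$ is a nontrivial subword of $w$. It is a proper subword because $w$ is cyclically reduced. Hence $u_1^{-1}u_j$ and its inverse are conjugate to nontrivial words of length at most $\ell-1$.

Let $\g\cdot a$ be obtained from $\g$ by multiplying the value of $X$ on the right by $a$. Then
\begin{equation}\label{foxEq}
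w(\g\cdot a)=w(\g)\,a',\qquad\text{where }a':=\prod_{j=1}^s(a^{e_j})^{u_j(\g)}.
\end{equation}

Let $P$ be a normal $p$-subgroup of $G$. The group $G$ acts on $P^{\ast}:=\operatorname{Hom}(P,\IF_p)$ by $(\xi t)(a)=\xi(a^{t^{-1}})$. For $a\in P$ and $\xi\in P^{\ast}$, we have
\[
\xi(a')=(\xi f(\g))(a),\qquad\text{where }f:=\sum_{j=1}^se_ju_j^{-1}.
\]
Corollary \ref{depCor} applies to this $f$ with $m=\ell-1$.

For fixed $\g$, the condition $w(\g\cdot a)\in H$ confines $a'$ to at most one coset of $H\cap P$. So if $W\leq P^{\ast}$ is a subspace vanishing on $H\cap P$, then
\begin{equation}\label{abEq}
\IP_{a\in P}\bigl(w(\g\cdot a)\in H\bigr)\leq2^{-\rk(f(\g)|W)}.
\end{equation}
The right-hand side depends only on the coset $\g P^d$.

For components we use a Hilbert--Schmidt estimate, which also covers diagonal point stabilizers.

\begin{lemma}\label{compLem}
Let $\Sigma$ be a conjugacy class of components of $G$ on which $G^{[k]}$ acts nontrivially. Let $E$ be their product, and let $\Sigma_0$ be the set of those not contained in $H$. Then $\Sigma_0\neq\emptyset$, and
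\[
q(1)\leq0.93^{\lceil|\Sigma_0|/(4\ell)\rceil}\,q(E)+2\ell\varepsilon .
\]
\end{lemma}

\begin{proof}
The set $\Sigma_0$ is nonempty because $G$ is faithful. Let $\mathcal O=\alpha E$, and let $\pi$ be the permutation representation on $\mathcal O$ of its stabilizer $HE$. All points of $\mathcal O$ are equally likely to be fixed, so
\[
q(1)=\IE\bigl[\mathbf 1_{w(\g)\in HE}\,\fpr(w(\g),\mathcal O)\bigr].
\]

Put $v_j=(u_1^{-1}u_j)(\g)$. By \eqref{epsEq} and Markov's inequality, outside an event of probability at most $2\ell\varepsilon$, at least half of the members of $\Sigma_0$ are moved by every $v_j$ with $j\neq1$. The graph joining $T$ to the components $T^{v_j}$, $j\neq1$, has degrees at most $2(s-1)$. So we can choose $I\subseteq\Sigma_0$ with $|I|\geq|\Sigma_0|/(4\ell)$ such that
\[
T^{v_j}\notin I\qquad\text{for all }T\in I\text{ and }j\neq1 .
\]
Both the exceptional event and the choice of $I$ can be made to depend only on $\g E^d$. It suffices to show that the mean of $\fpr(w(\g),\mathcal O)$ is at most $0.93^{|I|}$ on each remaining coset with $w(\g)\in HE$.

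Let $a=\prod_{T\in I}a_T$, where the $a_T$ are independent and uniform in $T^{u_1(\g)^{-1}}$. If $\g$ is uniform in its coset, then so is $\g\cdot a$. Fix $\g$, and put $Q=\IE_a\,\pi(a')$. By \eqref{foxEq} and the Cauchy--Schwarz inequality,
\[
\IE_a\fpr(w(\g\cdot a),\mathcal O)=\frac{\tr(\pi(w(\g))Q)}{|\mathcal O|}\leq\Bigl(\frac{\tr(QQ^{\ast})}{|\mathcal O|}\Bigr)^{1/2}.
\]

Lift $a'$ to the direct product of the members of $\Sigma$. By the choice of $I$, its coordinates at the $T\in I$ are independent and uniform. The same holds for $a'\tilde a'^{-1}$, where $\tilde a$ is an independent copy of $a$.

An irreducible character $\theta$ of this direct product is a product of irreducible characters $\theta_T$. If $\theta_T$ is nontrivial, then $\theta_T(1)\geq2$ and the mean of $|\theta_T|$ is at most $1$. Hence
\[
\frac{|\IE\,\theta(a'\tilde a'^{-1})|}{\theta(1)}\leq2^{-|\{T\in I\,\mid\,\theta_T\neq1\}|}=2^{-|I|}\,\bigl|\{J\subseteq I\mid\theta_T=1\text{ for all }T\in J\}\bigr| .
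\]
For $J\subseteq I$, let $E_J$ be the product of the members of $J$, and let $n_J$ be the common length of its orbits on $\mathcal O$. The fixed space of $E_J$ in $\pi$ has dimension $|\mathcal O|/n_J$. Summing over the constituents of $\pi|_E$ gives
\[
\frac{\tr(QQ^{\ast})}{|\mathcal O|}\leq2^{-|I|}\sum_{J\subseteq I}\frac1{n_J}.
\]

We claim that $n_J\geq2^{|J|/2}$. Choose a minimal $J'\subseteq J$ such that $E_{J'}$ has the same orbits on $\mathcal O$ as $E_J$. Adding the members of $J'$ one at a time at least doubles the orbit length at each step, so $n_J\geq2^{|J'|}$. On an orbit, $E_{J\setminus J'}$ centralizes a transitive group, so its image is semiregular. No member of $\Sigma_0$ fixes a point of $\mathcal O$, so $n_J\geq60^{|J\setminus J'|}$. The claim follows.

Thus $\tr(QQ^{\ast})/|\mathcal O|\leq((1+2^{-1/2})/2)^{|I|}\leq0.93^{2|I|}$, as required.
\end{proof}

\subsection{The loss of probability across a normal subgroup}

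Put $b:=a_\ell+2$. The first proposition shows that every sufficiently tall normal subgroup inside $G^{[k]}$ costs a constant factor.

\begin{proposition}\label{lossProp}
Let $K\trianglelefteq G$ with $K\leq G^{[k]}$ and $h(K)\geq b$. Then, with $\vartheta:=\eta_\ell/8$,
\[
q(1)\leq(1-\vartheta)\,q(K)+8\ell\varepsilon .
\]
\end{proposition}

\begin{proof}
Put $h=h(K)$, $D=K^{[h-2]}$ and $R=D^{[1]}$. Then $R$ is a nontrivial quasinilpotent normal subgroup of $G$.

Suppose first that $E(R)\neq1$. If $K$ normalized every component of $R$, then $K^{[4]}$ would centralize $E(R)$ by \eqref{schreier}. This is impossible, as $E(R)\leq R\leq K^{[4]}$. So $K$ acts nontrivially on some $G$-class of components of $R$, and Lemma \ref{compLem} gives the result.

Now let $R$ be nilpotent, and let $P\neq1$ be a Sylow $p$-subgroup of $R$. Since $P\not\leq H$, there is a nonzero $\xi\in P^{\ast}$ vanishing on $H\cap P$.

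The group $O^p(D)$ fixes no nonzero vector of $P^{\ast}$. Otherwise $D$ would fix one, so $R$ would have a quotient of order $p$ central in the corresponding quotient of $D$. That quotient of $D$ would be quasinilpotent, contrary to $R=D^{[1]}$.

Hence there is a $p'$-element $z\in D$ with $\nu:=\xi z-\xi\neq0$. Let $V$ be an irreducible quotient of the $\overline{\IF}_pG$-module generated by $\nu$, and let $\bar\nu\neq0$ be the image of $\nu$. Since $z$ has order prime to $p$, we have $\nu\in\nu(z-1)\IF_p[z]$. So $z$ moves $\bar\nu$, and therefore $h(K,V)\geq h-1\geq a_\ell$. Let $W$ be the $K$-submodule generated by $\bar\nu$.

Call a coset $\mathcal C$ of $K^d$ \emph{dense} if $\IP(w(\g)\in H\mid\mathcal C)\geq1-\vartheta$. The event $w(\g)\in HK$ is a union of cosets of $K^d$, so
\[
q(1)\leq(1-\vartheta)\,q(K)+\IP(\g\text{ lies in a dense coset}).
\]

Let $\mathcal C$ be dense. By \eqref{abEq}, $\IP(\xi f(\g)\neq0\mid\mathcal C)\leq2\vartheta$. Conjugation by $y\in K$ permutes $\mathcal C$, and $\xi yf(\g)=\xi f(y\g y^{-1})y$. So the same bound holds for each vector $\xi y$. Consequently
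\[
\IP(\bar\nu yf(\g)\neq0\mid\mathcal C)\leq4\vartheta\qquad\text{for all }y\in K.
\]

The space $W$ has a basis consisting of vectors $\bar\nu y$. So the mean of $\rk(f(\g)|W)$ on $\mathcal C$ is at most $4\vartheta\dim W$. By Markov's inequality, at least half of $\mathcal C$ satisfies $\rk(f(\g)|W)\leq\eta_\ell\dim W$. By Corollary \ref{depCor}, the dense cosets have total measure at most $8\ell\varepsilon$.
\end{proof}

A very tall subgroup might offer no intermediate system of orbits, so that Proposition \ref{lossProp} could be used only once. In that situation the single step costs much more.

\begin{proposition}\label{jumpProp}
There is $\beta=\beta(\ell)>0$ with the following property. Let $K\trianglelefteq G$ with $K\leq G^{[k]}$ and $h(K)\geq b$. Suppose that every nontrivial normal subgroup of $G$ contained in $K$ has the same orbits on $\Lambda$ as $K$. Then
\[
q(1)\leq\e^{-\beta h(K)}q(K)+8\ell\varepsilon .
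\]
\end{proposition}

\begin{proof}
Put $h=h(K)$, and let $A\leq K$ be a minimal normal subgroup of $G$. Then $K=A(H\cap K)$ and $q(A)=q(K)$.

\emph{Case 1: $A$ is an elementary abelian $p$-group.} On each $K$-orbit, $C_K(A)$ centralizes the transitive abelian group induced by $A$, and so induces that same group. Hence $C_K(A)$ is abelian and $h(K,A)\geq h-1$.

The annihilator $W$ of $H\cap A$ in $A^{\ast}$ is nonzero. It is $K$-invariant because $K=A(H\cap K)$. The module $A^{\ast}\otimes\overline{\IF}_p$ is a direct sum of irreducible $G$-modules, each with the same kernel as $A$. Choose a summand $V$ in which the projection $W_1$ of $W\otimes\overline{\IF}_p$ is nonzero.

The irreducible $K$-constituents of $V$ are conjugate under $G$, so $h(K,W_1)=h(K,V)\geq h-1$. By Lemma \ref{dimLem}, $\dim W_1\geq(h-1)/\kappa$. By Corollary \ref{depCor}, outside an event of probability at most $4\ell\varepsilon$,
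\[
\rk(f(\g)|W)\geq\rk(f(\g)|W_1)\geq\eta_\ell(h-1)/\kappa .
\]
Now \eqref{abEq} gives $q(1)\leq2^{-\eta_\ell(h-1)/\kappa}q(A)+4\ell\varepsilon$.

\emph{Case 2: $A$ is nonabelian.} Let $\Sigma$ be the set of simple factors of $A$. If $C_K(A)\neq1$, then $C_K(A)$ and $A$ are commuting transitive groups on each $K$-orbit, so they induce isomorphic groups there. In any case, therefore, $h(C_K(A))\leq1$. By \eqref{schreier}, the kernel of $K$ on $\Sigma$ has height at most $5$. So $h(K,\Sigma)\geq h-5$.

The set $\Sigma_0$ of Lemma \ref{compLem} is nonempty and invariant under $H$ and $A$, hence under $K$. The $K$-orbits on $\Sigma$ are permuted transitively by $G$, so $h(K,\Sigma_0)=h(K,\Sigma)$. Thus $|\Sigma_0|\geq(h-5)/\kappa$, and Lemma \ref{compLem} completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{permTheo}}

We show by induction on $\ell$ that $\varepsilon_\ell(k)$ decays exponentially in $k$, starting from $\varepsilon_0=0$. Since $\varphi_w$ is invariant under conjugation of $w$, it suffices to consider cyclically reduced words $w$ of length $\ell$. Let $G$ be faithful and transitive on $\Lambda$, with $h(G)>2k$. Put $D=G^{[k]}$, so that $h(D)>k$.

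For a normal subgroup $B\leq D$ of $G$, let $\overline B$ be the kernel of $D$ on the set $\Lambda/B$ of $B$-orbits. Then $\overline B$ is normal in $G$, contains $B$, and has the same orbits as $B$. Call $B$ \emph{closed} if $\overline B=B$. Choose a maximal chain of closed subgroups
\[
D=B_0>B_1>\cdots>B_n=1 .
\]

For $i<j$, consider the permutation group induced by $G$ on $\Lambda/B_j$. The image of $B_i$ in it is isomorphic to $B_i/B_j$ and lies in its $k$-th residual. So Proposition \ref{lossProp} compares $q(B_j)$ with $q(B_i)$ whenever $h(B_i/B_j)\geq b$.

If moreover $j=i+1$, then Proposition \ref{jumpProp} applies as well. Indeed, if $B_{i+1}<L\leq B_i$ and $L\trianglelefteq G$, then $\overline L=B_i$ by the maximality of the chain.

Put $i_0=0$. As long as possible, let $i_{t+1}$ be the least index greater than $i_t$ for which
\[
h_t:=h(B_{i_t}/B_{i_{t+1}})\geq b .
\]
The subgroup left at the end has height less than $b$, so $\sum_th_t\geq k-b$.

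If $h_t<2b$, apply Proposition \ref{lossProp} to $B_{i_t}/B_{i_{t+1}}$. If $h_t\geq2b$, then by the minimality of $i_{t+1}$ the last step $B_{i_{t+1}-1}/B_{i_{t+1}}$ has height at least $h_t/2\geq b$. We then apply Proposition \ref{jumpProp} to that step. In both cases
\[
q(B_{i_{t+1}})\leq\e^{-\gamma h_t}\,q(B_{i_t})+8\ell\varepsilon,
\]
where $\gamma:=\min\{\vartheta/(2b),\beta/2\}$ depends only on $\ell$. Iterating this inequality gives
\[
\varphi_w(\Lambda)=q(1)\leq\e^{-\gamma(k-b)}+\frac{8\ell}{1-\e^{-\gamma}}\,\varepsilon_{\ell-1}(k).
\]
The right-hand side also bounds $\varphi_v(\Lambda)$ for all shorter words $v$, so it bounds $\varepsilon_\ell(2k)$. This completes the induction. Theorem \ref{permTheo} follows by letting $G$ act on the cosets of $H$. \qed

\section{Characters and consequences}\label{sec5}

\subsection{Proof of Theorem \ref{charTheo}}

We may assume that $\chi$ is faithful and is afforded by a unitary module $V$. By enlarging $C$, we may also assume $h(G)\geq18$. Put $k=\lfloor h(G)/2\rfloor$ and $K=G^{[k]}$, so that $h(K)\geq h(G)/2\geq9$. Take $N$, $\Delta$ and $r$ from Proposition \ref{deltaProp}. We claim that
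\begin{equation}\label{traceEq}
|\tr(t|V_\omega)|\leq2^{-r/2}\dim V_\omega\qquad\text{if $t\in G_\omega$ is not $\omega$-small.}
\end{equation}
In case (A) there is no such $t$.

In case (B), the members of $\Sigma_\omega$ span commuting full matrix algebras of degree at least $2$. These give a decomposition $V_\omega=Y_1\otimes\cdots\otimes Y_m\otimes U$. Since $t$ permutes the algebras, it permutes the factors $Y_i$, up to unitary maps between them and a unitary map on $U$. On a cycle of $l$ factors of dimension $n$, its trace has absolute value at most $n$, while the dimension is $n^l$. So the cycle contributes at most $2^{1-l}$ to the normalized trace, and this is at most $2^{-l/2}$ when $l\geq2$. More than $r$ factors are moved, so \eqref{traceEq} holds.

In case (C), the commutators $[t,e]$ with $e\in P_{\omega,p}$ meet more than $2^r$ cosets of $Z(P_{\omega,p})$. Choose one commutator $y$ from each of these cosets. Noncentral elements of $P_{\omega,p}$ have trace zero, so these $y$ are pairwise orthogonal in the Hilbert--Schmidt inner product. Each $ty$ is conjugate to $t$. By Bessel's inequality,
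\[
2^r\,|\tr(t|V_\omega)|^2\leq\sum_y|\tr(ty|V_\omega)|^2\leq(\dim V_\omega)^2,
\]
which is \eqref{traceEq}.

Now $\chi(t)$ is the sum of $\tr(t|V_\omega)$ over the $\omega$ fixed by $t$. The proportion of $\omega$ for which $t$ is $\omega$-small is at most $2\fpr(t,\Delta)$. Hence
\[
\frac{|\chi(t)|}{\chi(1)}\leq2\fpr(t,\Delta)+2^{-r/2}\qquad\text{for all }t\in G.
\]
Put $t=w(\g)$ and take expectations. By \eqref{epsEq}, the result is at most $2\varepsilon_\ell(k)+2^{-r/2}$. Both $k$ and $r$ grow linearly with $h(G)$, so Theorem \ref{permTheo} finishes the proof. \qed

\subsection{Proof of Theorem \ref{rankTheo}}

We may assume $h(G)\geq2a_s$. Put $k=\lfloor h(G)/2\rfloor$ and $K=G^{[k]}$. The module $V\otimes\overline{\IF}$ is a direct sum of irreducible modules $V_i$. Each $V_i$ is faithful, since its kernel is a normal subgroup with nonzero fixed vectors in $V$.

If $\rk f(\g)\leq\frac12\eta_s\dim V$, then the $V_i$ with $\rk(f(\g)|V_i)\leq\eta_s\dim V_i$ carry at least half of the dimension. Apply Corollary \ref{depCor} to each $V_i$, with $W=V_i$ and $m=2\ell$. By Markov's inequality, the event in question has probability at most $8s\,\varepsilon_{2\ell}(k)$. Now use Theorem \ref{permTheo}. \qed

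\subsection{Proofs of the corollaries}

For Corollary \ref{freeCor}: The assertion means that the normalized trace of every nontrivial word in the random elements tends to $0$ in probability. This follows from Theorem \ref{charTheo} and Markov's inequality.

For Corollary \ref{mixCor}: The distribution of $w(\g)$ is a class function. So the averaging operator acts on the $\chi$-isotypic part of $L^2(G)$ as the scalar $\IE\,\chi(w(\g))/\chi(1)$. The function $\psi$ involves only characters whose kernels do not contain $G^{[k]}$. For these, $h(G/\ker\chi)>k$, and Theorem \ref{charTheo} applies.

For Corollary \ref{profCor}: Let $w\neq1$. Applying Theorem \ref{permTheo} to the open subgroups containing $H$ shows that $\IP(w(\g)\in H)=0$. By Fubini's theorem, the fixed point set of $w(\g)$ is null for almost every $\g$. In particular $w(\g)\neq1$. There are only countably many words.

For Corollary \ref{larsenCor}: The word $w(X_1,\ldots,X_d)w(X_{d+1},\ldots,X_{2d})^{-1}$ is nontrivial and takes the value $1$ with probability at least $\rho^2$. Apply Theorem \ref{permTheo} to it with $H=1$. \qed

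\section{Examples}\label{sec6}

\begin{example}\label{ex1}
The iterated wreath product of $h$ copies of $\Alt(5)$ has height $h$ and acts transitively on $5^h$ points. With probability $5^{-dh}$, all entries of $\g$ fix a given point, and then so does $w(\g)$. So for no word can the bound in Theorem \ref{permTheo} decay faster than exponentially.
\end{example}

\begin{example}\label{ex2}
Let $G=\Alt(5)\wr Q$, where $Q$ is a regular elementary abelian $2$-group of order $m$, and let $G$ act on $5m$ points. The square of a random element fixes a given point with probability at least $1/5$. It equals the identity with probability at most $\max\{60^{-m/2},(16/60)^m\}$. So the hypothesis that $w(\g)$ often lies in a core-free subgroup is strictly weaker than a probabilistic identity with respect to $w$.
\end{example}

\begin{example}
For primes $p\geq5$, Razmyslov \cite{Raz} constructed finite groups of exponent $p$ and unbounded derived length. They have irreducible quotient representations of unbounded derived length, in all of which $X_1^p$ is a law. So even for solvable groups, the height cannot be replaced by the derived length in our theorems.
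\end{example}

\begin{thebibliography}{99}

\bibitem{Ab} M. Ab\'ert, Group laws and free subgroups in topological groups, \emph{Bull. London Math. Soc.} 37 (2005), 525--534.

\bibitem{AV} M. Ab\'ert and B. Vir\'ag, Dimension and randomness in groups acting on rooted trees, \emph{J. Amer. Math. Soc.} 18 (2005), 157--192.

\bibitem{AG} M. Aschbacher and R. Guralnick, Some applications of the first cohomology group, \emph{J. Algebra} 90 (1984), 446--460.

\bibitem{Bor} A. Bors, Fibers of word maps and the multiplicities of non-abelian composition factors, \emph{Internat. J. Algebra Comput.} 27 (2017), 1121--1148.

\bibitem{BS} A. Bors and A. Shalev, Words, permutations, and the nonsolvable length of a finite group, arXiv:1904.02370.

\bibitem{Fit} \emph{Fitting height and lengths of laws in finite solvable groups}, arXiv:2304.04466.

\bibitem{FLP} F. Fumagalli, F. Leinen and O. Puglisi, An upper bound for the nonsolvable length of a finite group in terms of its shortest law, arXiv:2101.09119.

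\bibitem{GLS} D. Gorenstein, R. Lyons and R. Solomon, \emph{The Classification of the Finite Simple Groups, Number 3}, Amer. Math. Soc., 1998.

\bibitem{HTV} I. de las Heras, T. Toti and M. Vannacci, Engel probability in wreath products of $p$-groups, arXiv:2607.11605.

\bibitem{HB} B. Huppert and N. Blackburn, \emph{Finite Groups III}, Springer, 1982.

\bibitem{Kha} V. K. Kharchenko, Generalized identities with automorphisms, \emph{Algebra and Logic} 14 (1975), 132--148.

\bibitem{KS15} E. I. Khukhro and P. Shumyatsky, Nonsoluble and non-$p$-soluble length of finite groups, \emph{Israel J. Math.} 207 (2015), 507--525.

\bibitem{KOTVW} S. Kionke, N. Otmen, T. Toti, M. Vannacci and T. Weigel, On probabilistic identities and coset identities in pro-$p$ groups, arXiv:2507.19086.

\bibitem{LS16} M. Larsen and A. Shalev, A probabilistic Tits alternative and probabilistic identities, \emph{Algebra Number Theory} 10 (2016), 1359--1371.

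\bibitem{LS18} M. Larsen and A. Shalev, Words, Hausdorff dimension and randomly free groups, \emph{Math. Ann.} 371 (2018), 1409--1427.

\bibitem{LOST} M. W. Liebeck, E. A. O'Brien, A. Shalev and P. H. Tiep, The Ore conjecture, \emph{J. Eur. Math. Soc.} 12 (2010), 939--1008.

\bibitem{MW} O. Manz and T. R. Wolf, \emph{Representations of Solvable Groups}, Cambridge Univ. Press, 1993.

\bibitem{New} M. F. Newman, The soluble length of soluble linear groups, \emph{Math. Z.} 127 (1972), 59--70.

\bibitem{Nic} A. Nica, Asymptotically free families of random unitaries in symmetric groups, \emph{Pacific J. Math.} 157 (1993), 295--310.

\bibitem{PV} L. Putignano and M. Vannacci, Comparing word probabilities in finite groups, arXiv:2610.23100.

\bibitem{Raz} Yu. P. Razmyslov, On Engel Lie algebras, \emph{Algebra i Logika} 10 (1971), 33--44.

\bibitem{Voi} D. Voiculescu, Limit laws for random matrices and free products, \emph{Invent. Math.} 104 (1991), 201--220.

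\end{thebibliography}

\end{document}
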